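\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Av}{\mathbf E}
\newcommand{\be}{\mathbf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\sd}{\mathsf d}
\newcommand{\sS}{\mathsf S}
\newcommand{\sI}{\mathsf I}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Tr}{Tr}
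\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Stochastic Bifurcation in Infinite Domains:\\
A First-Order Transition at Fixed Noise Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Swift--Hohenberg equation in two and three dimensions, driven by
space-time white noise and by a weak periodic force. For every sufficiently small,
but fixed, noise strength, we prove that the infinite system has a first-order phase
transition. The mean intensity jumps at a critical value of the bifurcation parameter,
and two stationary solutions coexist there. This is the noise-induced transition
predicted by Brazovskii and by Swift and Hohenberg, here in the presence of a small
ordering field. The proof cuts and pastes stochastic controls, and uses neither
reflection positivity nor a cluster expansion.
\end{abstract}

\tableofcontents

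\section{Introduction}

We prove that weak additive noise makes the onset of patterns in an infinite medium
discontinuous. The model is the stochastic Swift--Hohenberg equation in dimension two
or three, with a small periodic force that singles out one family of rolls. The noise
strength stays fixed while the domain grows, so the result is a phase transition in the
strict sense.

In one dimension, the effect of noise near onset is well understood. Bl\"omker, Hairer
and Pavliotis \cite{BHP} approximated the solutions and the invariant measures on large
intervals by those of a stochastic Ginzburg--Landau equation. The approximation of
solutions was extended to the line in \cite{BBS}, and anisotropic equations in higher
dimension were studied in \cite{FGST,LS}. These results concern bounded rescaled times
or bounded rescaled domains. They do not say whether the stationary state of the
infinite system bifurcates; see the discussion at the end of \cite{BB}.

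For the isotropic operator in dimension $d\ge2$, a whole sphere of wave vectors loses
stability at once, and physicists have long expected a different picture.
Brazovskii \cite{Br} and Swift and Hohenberg \cite{SH} argued, by a self-consistent
(Hartree) approximation, that the fluctuations of these modes delay the onset of rolls
and turn it into a first-order transition. The prediction underlies the theory of
microphase separation in symmetric block copolymers \cite{FH}, and it has been tested in
convection experiments \cite{OA}; see also \cite{HS}. We know of no published proof.

There are two difficulties. The first is to justify the Hartree approximation for weak
noise. The second is that a jump which appears in a limit need not be present before the
limit is taken. This is familiar from Kac potentials, where the limiting jump
\cite{LP} occurs even in dimension one, while a jump at finite range requires much more
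\cite{LMP,HJLP}. The usual tools for the second step are reflection positivity \cite{KS}
and Pirogov--Sinai theory \cite{PS,Za}. The first is not available, since the covariances
involved change sign. The second rests on convergent expansions for both phases, and here
the phases are not small perturbations of minimisers of the energy: the fluctuations are
as large as the pattern.

\subsection{Setting and results}

Let $d\in\{2,3\}$, let $\xi$ be space-time white noise, and consider
\begin{equation}\label{SH}\tag{SH}
\partial_tU=-(1+\Delta)^2U+\eps^2\nu U-U^3+\sqrt2\,h\,\eps^3\cos x_1+c_d\,\eps^{3/2}\xi .
\end{equation}
The scaling is that of \cite{BHP}. We take $c_d^2=8\pi^{d-2}$, which only fixes the
relation between $\eps$ and the noise strength. The constant $h>0$ is the field conjugate
to the roll amplitude.

For an integer $M$, impose periodic boundary conditions on a cube of side
$2\pi M\lceil 1/(2\pi\eps)\rceil$. Then \eqref{SH} is a gradient system, and its Gibbs
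measure, given in \eqref{e:mu} below, is invariant (cf.\ \cite{DZ}). Let
$\rho_{\eps,M}(\nu)$ be the expectation of the spatial average of $\eps^{-2}U^2$ under this
measure. By Lemma~\ref{l:limit}, there is a non-decreasing function $\rho_\eps$ such that
$\rho_{\eps,M}\to\rho_\eps$ as $M\to\infty$, at all continuity points of $\rho_\eps$. We call
$\rho_\eps$ the \emph{mean intensity} of the infinite system.

The transition is located by the \emph{Hartree function}
\begin{equation}\label{e:H}
\cH_\nu(b,v)=\frac1v-\nu(b^2+v)+\frac32v^2+3b^2v+\frac34b^4-2hb,\qquad b\ge0,\ v>0 .
\end{equation}
Lemma~\ref{l:H} gives an explicit constant $h_c\approx0.2$ with the following property.
For $0<h<h_c$, there is a unique $\nu_\star$ at which $\cH_\nu$ has two global minimisers
$(b_0,v_0)$ and $(b_1,v_1)$. We write
\[
\cH_\star=\min\cH_{\nu_\star},\qquad \rho_i=b_i^2+v_i,\qquad r_i=v_i^{-2},
\]
and we order the minimisers so that $b_0<b_1$. Then $\rho_0<\rho_1$ and $r_0<r_1$.
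Our main result is the following.

\begin{theorem}[\textbf{First-order transition}]\label{t:main}
Let $d\in\{2,3\}$ and $0<h<h_c$. There is $\eps_0>0$ such that, for every
$\eps\in(0,\eps_0]$, the mean intensity $\rho_\eps$ is discontinuous at some point
$\nu_c=\nu_c(\eps)$. Moreover, as $\eps\to0$,
\[
\nu_c\to\nu_\star,\qquad \rho_\eps(\nu_c-)\to\rho_0,\qquad \rho_\eps(\nu_c+)\to\rho_1 .
\]
\end{theorem}

We also describe the two phases. Let $\Psi_i$ be the centred Gaussian field on $\R^d$
with covariance operator $\frac12c_d^2\eps\,((1+\Delta)^2+\eps^2r_i)^{-1}$. For small $\eps$,
it is an isotropic random wave with wave number close to $1$ and variance close to $v_i$.
A \emph{stationary solution} on $\R^d$ means a non-anticipating distributional solution
in $L^4_{\rm loc}(\R^d\times\R)$, on some probability space, which is stationary in time.

\begin{theorem}[\textbf{Coexistence}]\label{t:coex}
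In the setting of Theorem~\ref{t:main}, equation \eqref{SH} on $\R^d$ with $\nu=\nu_c(\eps)$
has two stationary solutions $U_0$ and $U_1$ with different laws. There are couplings of
$U_i(\cdot,0)$ with $\Psi_i$, invariant under translations by $2\pi\Z\times\R^{d-1}$, such that
\[
\E\int_{[0,2\pi]^d}\bigl|\eps^{-1}U_i(x,0)-\sqrt2\,b_i\cos x_1-\Psi_i(x)\bigr|^2\,dx\to0
\qquad\text{as }\eps\to0 .
\]
\end{theorem}

The field $h$ may be as small as we like, and the jump does not close as $h\to0$.
Numerically, in that limit $\nu_\star\approx4.22$, the intensity jumps from $1.55$ to $2.14$,
and the roll amplitude $b$ jumps from $0$ to $1.21$. However, $\eps_0$ depends on $h$, and
we do \emph{not} obtain a transition at fixed $\eps$ for $h=0$. Section~\ref{s:scope}
explains why.

The proof represents the free energy as the value of a stochastic control problem,
following F\"ollmer and Bou\'e--Dupuis \cite{FW,BD,Le}. This representation was brought to
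field theory by Barashkov and Gubinelli \cite{BG}, and it was combined with reflection
positivity to study the phase transition of $\phi^4_3$ in \cite{CGW}. We use the fact that
the cost is local in space, so that controls can be cut and pasted like configurations in a
ground state problem. A short comparison argument (Lemma~\ref{l:insert}) then replaces the
expansions of Pirogov--Sinai theory. From that theory we keep the induction on the size of
contours \cite{Za}. The sources of the other tools are named where they are used.

Section~\ref{s:formal} explains \eqref{e:H} and sets up the control problem.
Section~\ref{s:excess} shows that interfaces between the two phases cost energy, and
Section~\ref{s:cut} compares this cost with their entropy. Theorems~\ref{t:main} and
\ref{t:coex} are proved in Sections~\ref{s:main} and \ref{s:stat}. Section~\ref{s:quartic}
justifies the Hartree approximation, in the local form needed in Section~\ref{s:excess}.

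\section{Formal Derivation of the Main Result}\label{s:formal}

Write $U(x)=\eps\phi(\eps x)$ and let $\T$ be the rescaled torus. Set
\[
\cL=\eps^{-1}(1+\eps^2\Delta),\qquad \cA=\cL^2+1,\qquad
\be(x)=\sqrt2\cos(x_1/\eps),\qquad N=c_d^{-2}\eps^{1-d},
\]
and, suppressing the dependence on $x$,
\[
P(\phi)=-\nu\phi^2+\tfrac12\phi^4-2h\be\phi,\qquad V(\phi)=P(\phi)-\phi^2 .
\]
Let $\gamma$ be the centred Gaussian measure with covariance $(2N\cA)^{-1}$. Since $d<4$, it
is carried by continuous functions. The Gibbs measure is
\begin{equation}\label{e:mu}
\mu(d\phi)=\exp\Bigl(NF-N\int_\T V(\phi)\,dx\Bigr)\gamma(d\phi).
\end{equation}
The normalisation $F=F_M(\nu)$ is concave in $\nu$, and $F_M'=-|\T|\rho_{\eps,M}$.

The symbol of $\cL$ is $s(k)=(1-\eps^2|k|^2)/\eps$. By our choice of $c_d$, sums over the
dual lattice of $\T$ satisfy
\begin{equation}\label{e:dos}
\lim_{M\to\infty}\frac1{2N|\T|}\sum_k\Phi(s(k))
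=\frac1\pi\int_{-\infty}^{1/\eps}\Phi(s)\,(1-\eps s)^{(d-2)/2}\,ds
\end{equation}
for piecewise continuous $\Phi$ with $|\Phi(s)|\le C(1+s^2)^{-1}$. There are therefore of
order $N$ nearly critical modes per unit volume. In dimension one $N$ is of order one, which
is the regime of \cite{BHP}. Here $N$ is large. Define
\[
g(r)=\frac1{2N|\T|}\sum_k\log\frac{s(k)^2+r}{s(k)^2+1}.
\]
As $M\to\infty$ and then $\eps\to0$, \eqref{e:dos} gives $g(r)\to2\sqrt r-2$ and
$g'(r)\to r^{-1/2}$, locally uniformly in $r>0$.

Now make the ansatz that $\phi$ is Gaussian, with mean $b\be$ and covariance
$(2N)^{-1}(\cL^2+r)^{-1}$. Its pointwise variance is $v=g'(r)\approx r^{-1/2}$. Its relative
entropy with respect to $\gamma$, divided by $N|\T|$, is
\begin{equation}\label{e:gauss}
b^2+g(r)-(r-1)g'(r)\approx b^2+v+v^{-1}-2 .
\end{equation}
The mean of $\phi^4$ is $\frac32b^4+6b^2v+3v^2$. Adding the mean of $V(\phi)$ to
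\eqref{e:gauss}, we find the free energy density $\cH_\nu(b,v)-2$. Its critical points solve
\[
(\nu-3v)\,b-\tfrac32b^3+h=0,\qquad v^{-2}=3(b^2+v)-\nu .
\]
Without noise, only the first equation remains, with $v=0$. It then has a single positive
root, which is analytic in $\nu$. The jump is thus entirely due to the noise.

\subsection{Scope of the argument}\label{s:scope}

We use $h>0$ in an essential way only in \eqref{e:pin}, where it fixes the direction and the
phase of the rolls. Any two samples of the ordered phase then look alike, and they can be
joined at negligible cost. For $h=0$ they may have different orientations, and joining them
would create a grain boundary, which we expect to cost as much as an interface between the two
phases. A different idea is needed in that case.

\subsection{Notations, cells, and controls}

Constants $c,C>0$ depend only on $d$ and $h$, unless stated otherwise. Throughout, $\eps$ is
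small and $M\ge M_0(\eps)$. We take $M_0(\eps)$ so large that the sums over the dual lattice
appearing below obey the same estimates as the corresponding integrals. Except where stated,
we assume $|\nu-\nu_\star|\le\tau_\eps$ for a given function $\tau_\eps\to0$, which is arbitrary
until Section~\ref{s:main}. The symbol $o(1)$ denotes a quantity that tends to zero with $\eps$,
\emph{uniformly in $M$, in $\nu$, and in the sets and controls involved}.

The torus consists of $M^d$ cubic cells $Q_j$, $j\in\Lambda=(\Z/M\Z)^d$. Their side lies in
$[1,2]$ and is a period of $\be$, so $\mu$ is invariant under the action of $\Lambda$. We identify
$A\subset\Lambda$ with the union of its cells and write $|A|$ for its volume. Distances in $\Lambda$
are taken in the maximum norm. We write $j\sim k$ if $|j-k|\le1$, and $A^t$ for the set of cells at
distance at most $t$ from $A$. The boundary of $A$ is $\partial A=A^1\cap(\Lambda\setminus A)^1$.
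For a \emph{labelling} $\alpha:\Lambda\to\{0,1\}$, we put $\partial\alpha=\partial\{\alpha=1\}$.

Fix a partition of unity $(\psi_j)_{j\in\Lambda}$, made of translates of one smooth function, with
$\psi_j$ supported in $\{j\}^1$ and $\|\psi_j\|_{C^2}\le C$. The cut-off
$\psi_A=\sum_{j\in A}\psi_j$ equals the indicator of $A$ outside $\partial A$.

Let $(W_t)_{t\in[0,1]}$ be a Brownian motion such that $W_1$ has law $\gamma$. (This time is
unrelated to the time in \eqref{SH}.) A \emph{control} is a progressively measurable process $u$ with
values in $H^2(\T)$, for some filtration $(\mathcal F_t)$ in which $W$ is a Brownian motion, such that
\[
\cK(u)=\E\int_0^1\!\!\int_\T\bigl((\cL u_t)^2+u_t^2\bigr)\,dx\,dt<\infty .
\]
Its field and its energy are
\[
\phi^u=W_1+Ju,\qquad Ju=\int_0^1u_t\,dt,\qquad \cE(u)=\cK(u)+\E\int_\T V(\phi^u).
\]
We only consider controls with $\E\int(Ju)^4<\infty$. We use the local norms
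\[
\|u\|_A^2=\E\int_0^1\!\!\int_A\bigl((\cL u_t)^2+\eps^2|\nabla u_t|^2+u_t^2\bigr)\,dx\,dt,
\qquad\|u\|=\|u\|_\T .
\]
Integration by parts gives $\|u\|^2\le C\cK(u)$. Since
$\cL(\psi u)=\psi\cL u+2\eps\nabla\psi\cdot\nabla u+\eps u\Delta\psi$, we also have
$\|\psi_Bu\|_A\le C\|u\|_A$ for all $A,B\subset\Lambda$.

The following result is due to F\"ollmer. See \cite[Proposition~1 and Theorem~2]{Le}, where the
proofs use only Girsanov's theorem and martingale representation, and \cite{FW} for infinitely many
components.

\begin{proposition}\label{p:foll}
Every control satisfies $\Ent(\mathrm{Law}\,\phi^u\,|\,\gamma)\le N\cK(u)$. Every probability measure
of finite relative entropy is the law of some $\phi^u$ for which equality holds.
\end{proposition}

It follows that $\cE(u)\ge F$ for every control. It also follows that, for each event $\Omega$ with
$\mu(\Omega)>0$, there is a control with
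\begin{equation}\label{e:cond}
\mathrm{Law}\,\phi^u=\mu(\,\cdot\,|\,\Omega),\qquad \cE(u)=F-N^{-1}\log\mu(\Omega).
\end{equation}
Finitely many controls can be realised on one space with the same $W$, by making them conditionally
independent given $W$. This is the construction of Yamada and Watanabe \cite[Section~5.3]{KaS}.
A random choice among them, made at time $0$, is again a control.

The two phases are represented by the controls
\[
w^i_t=b_i\be-(r_i-1)\int_0^t\bigl(\cA+(1-s)(r_i-1)\bigr)^{-1}dW_s,\qquad i=0,1 .
\]
The field of $w^i$ is $\phi^i=b_i\be+\int_0^1\cA(\cA+(1-s)(r_i-1))^{-1}dW_s$. It is Gaussian with
covariance $(2N)^{-1}(\cL^2+r_i)^{-1}$, and $\cK(w^i)/|\T|$ is the left side of \eqref{e:gauss} at
$(b_i,r_i)$. Put $V_i(\phi)=r_i(\phi-b_i\be)^2-\phi^2$. Since $\cL\be=0$, these formulas give
\begin{equation}\label{e:EL}
2\cA w^i_t+\E\bigl[V_i'(\phi^i)\,\big|\,\mathcal F_t\bigr]=0,
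\end{equation}
and, for $\nu$ in any bounded set,
\begin{equation}\label{e:fi}
\cK(w^i)+\E\int V_i(\phi^i)=g(r_i)|\T|,\qquad
\cE(w^i)=f_i|\T|,\quad f_i=\cH_\nu(b_i,v_i)-2+o(1).
\end{equation}
All cells contribute equally to these quantities, and $\|w^i\|_{Q_j}\le C$. Note that
$F\le f_i|\T|$. For a labelling $\alpha$, we set $w^\alpha=\sum_j\psi_jw^{\alpha_j}$. We write
$f_\alpha$, $r_\alpha$, $V_\alpha$, and so on, for the objects equal to $f_{\alpha_j}$,
$r_{\alpha_j}$, $V_{\alpha_j}$ on $Q_j$.

Finally, let $|\phi|_j^2$ be the average of $\phi^2$ over $Q_j$. The \emph{labels} of $\phi$ are
\[
\sigma_j(\phi)=1\quad\text{if }|\phi|_j^2>\tfrac12(\rho_0+\rho_1),\qquad
\sigma_j(\phi)=0\quad\text{otherwise}.
\]
By the Gaussian Poincar\'e inequality, $|\phi^i|_j$ has variance at most $C/N$. Hence, if $u=w^i+z$
on $Q_j$, then
\begin{equation}\label{e:label}
\mathbb P\bigl(\sigma_j(\phi^u)\ne i\bigr)\le C\,\E\bigl(|\phi^u|_j-\sqrt{\rho_i}\bigr)^2
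\le C\|z\|_{Q_j}^2+o(1).
\end{equation}

\section{Bounds on the Excess Energy}\label{s:excess}

We first bound from below the energy of a control that agrees with the pure phases outside a set $S$.
It is essential that the error is proportional to $|S|$ and not to $|\T|$.

\begin{theorem}[\textbf{Excess energy}]\label{t:excess}
Let $\alpha$ be a labelling, let $S\supset\partial\alpha$, and let $z$ be a control that vanishes
outside $S$. Put $u=w^\alpha+z$, $\sigma=\sigma(\phi^u)$ and
\[
X=\cE(u)-\int_\T f_\alpha .
\]
Let $\partial_S\sigma$ be the set of $j\in S$ such that $\sigma_j\ne\sigma_k$ for some $k\in S$ with
$k\sim j$. Then
\begin{align}
\E|\partial_S\sigma|&\le CX+o(1)|S|,\label{e:P1}\\
\|z\|^2&\le C\bigl(X+|\partial\alpha|+\E|S\cap\{\sigma\ne\alpha\}|\bigr)+o(1)|S|.\label{e:P2}
\end{align}
\end{theorem}

The proof has two ingredients. To state them, fix a large constant $L$ as in Lemma~\ref{l:H}, and
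truncate the function $1/v$ by setting
\[
\Theta(v)=\max_{L^{-2}\le\lambda\le L^2}\bigl(2\sqrt\lambda-\lambda v\bigr),\qquad v\ge0 .
\]
The maximiser $\lambda(v)=-\Theta'(v)$ is the point of $[L^{-2},L^2]$ closest to $v^{-2}$. It is
bounded and Lipschitz, and $\lambda(v_i)=r_i$. Given a mean $m(x)$ and a variance $v(x)$, we measure
the distance to the two phases by
\[
\sd_i=(m-b_i\be)^2+\min\{|v-v_i|,|v-v_i|^2\},\qquad \sd=\min\{\sd_0,\sd_1\}.
\]
The first ingredient says that the Hartree approximation is a lower bound, once we condition on a
small amount of information. It is proved in Section~\ref{s:quartic}. We write $\sI$ for mutual
information.

\begin{proposition}\label{p:hartree}
Suppose that $\phi=\phi^u$ satisfies $\|u\|^2_{S^3}+\E\int_{S^3}\phi^4\le C|S|$. Then, on an extension
of the probability space, there is a random variable $Y$ that determines $(\sigma_j(\phi))_{j\in S}$
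and satisfies $\sI(\phi;Y)\le o(1)N|S|$, such that $m=\E[\phi|Y]$ and $v=\E[(\phi-m)^2|Y]$ obey
\begin{equation}\label{e:hartree}
\E\int_S\bigl(P(\phi)+\Theta(v)-\cH_\star\bigr)\ge c\,\E\int_S\sd-o(1)|S| .
\end{equation}
\end{proposition}

The second ingredient is the source of the surface tension. For a function $\lambda$ on $\T$, put
\[
\cD_j(\lambda)=\sum_{k\sim j}\int_{Q_j}\int_{Q_k}(\lambda(x)-\lambda(y))^2\,dy\,dx .
\]

\begin{lemma}\label{l:GT}
For every measurable $\lambda:\T\to[L^{-2},L^2]$,
\[
-\frac1N\log\int\exp\Bigl(-N\int_\T(\lambda-1)\phi^2\Bigr)\gamma(d\phi)
\ge\int_\T g(\lambda)+c\sum_j\cD_j(\lambda).
\]
\end{lemma}

\begin{proof}
The left side is $(2N)^{-1}\log\det(\cA^{-1}(\cL^2+\lambda))$. Using
$\log(a/b)=\int_0^\infty(e^{-tb}-e^{-ta})\,dt/t$, we see that it exceeds $\int g(\lambda)$ by
\[
\frac1{2N}\int_0^\infty\Tr\bigl(e^{-t\cL^2}e^{-t\lambda}-e^{-t(\cL^2+\lambda)}\bigr)\frac{dt}t .
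\]
Let $A=e^{-t\cL^2/2}$ and $B=e^{-t\lambda/2}$. The Golden--Thompson inequality for the Hilbert--Schmidt
norm \cite[Chapter~8]{Si} states that $\Tr e^{-t(\cL^2+\lambda)}\le\Tr(ABAB)$. The trace above is
therefore at least
\[
\Tr(A^2B^2-ABAB)=\tfrac12\|AB-BA\|_{\rm HS}^2
=\frac1{2|\T|}\sum_q|\hat B(q)|^2\sum_k\bigl(A(k+q)-A(k)\bigr)^2 ,
\]
where $A(k)=e^{-ts(k)^2/2}$ and $\hat B$ denotes the coefficients in the orthonormal Fourier basis.

We keep only $t\in[1,2]$, and only those $k$ with $s(k)\in[-2,-1]$ and $k\cdot q\ge\frac12|k||q|$. There
are at least $cN|\T|$ such $k$. They satisfy $s(k+q)\le s(k)-|q|$, and hence
$A(k)-A(k+q)\ge c\min\{1,|q|\}$. So the trace is at least
\[
cN\sum_q\min\{1,|q|^2\}|\hat B(q)|^2\ge cN\sum_j\cD_j(B)\ge cN\sum_j\cD_j(\lambda).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:excess}]
Write $\phi=\phi^u$. On a cell $Q_j$ outside $S$ we have $\phi=\phi^{\alpha_j}$. By \eqref{e:fi}, it follows
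that
\begin{equation}\label{e:X}
X=\cK(u)+\E\int_{\T\setminus S}\bigl(V_\alpha(\phi)-g(r_\alpha)\bigr)+\E\int_S\bigl(V(\phi)-f_\alpha\bigr).
\end{equation}

\emph{Step 1: comparison with a quadratic energy.}
Expand $\cK(u)+\E\int_\T V_\alpha(\phi)$ in powers of $z$. The constant term is
$\int g(r_\alpha)+O(|\partial\alpha|)$, by \eqref{e:fi}. The quadratic term is
\[
\cK(z)+\E\int(r_\alpha-1)(Jz)^2\ge\min\{1,r_0\}\,\cK(z).
\]
For the linear term, split $z=\sum_i\psi_{\{\alpha=i\}}z$. If we replace $w^\alpha$ and $V_\alpha$ by $w^i$
and $V_i$, the contribution of the $i$-th piece vanishes by \eqref{e:EL}. This replacement changes the
integrand only on $\partial\alpha$. The linear term is therefore $O(|\partial\alpha|^{1/2}\|z\|)$. Together
with \eqref{e:X}, this gives
\begin{equation}\label{e:Q}
c\|z\|^2+\E\int_S\bigl(V(\phi)-V_\alpha(\phi)+g(r_\alpha)-f_\alpha\bigr)\le X+C|\partial\alpha| .
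\end{equation}
The integrand is at least $\frac14\phi^4-C$. If $X\ge|S|$, then \eqref{e:P2} follows, and \eqref{e:P1} is
trivial. We may thus assume $X\le|S|$. Then \eqref{e:Q} shows that Proposition~\ref{p:hartree} applies. Let
$Y$, $m$, $v$ be as given there.

\emph{Step 2: the entropy.}
Define $\lambda=\lambda(v)$ on $S$ and $\lambda=r_\alpha$ outside $S$. Let $\mu_Y$ be the conditional law of
$\phi$ given $Y$, and let $\mu_Y^\circ$ be that of $\phi-m$. Proposition~\ref{p:foll} and the Cameron--Martin
formula give
\[
N\cK(u)+\sI(\phi;Y)\ge\E\Ent(\mu_Y|\gamma)=N\E\langle m,\cA m\rangle+\E\Ent(\mu^\circ_Y|\gamma).
\]
We bound the last entropy by the Gibbs variational inequality and Lemma~\ref{l:GT}. This yields
\[
\cK(u)\ge\E\int_\T\bigl(m^2-(\lambda-1)v+g(\lambda)\bigr)+c\,\E\sum_j\cD_j(\lambda)-o(1)|S| .
\]
Insert this into \eqref{e:X}. Outside $S$ the terms add up to
$\E\,r_\alpha(m-b_\alpha\be)^2\ge0$, with no error. On $S$ we use
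$g(\lambda)-f_\alpha=2\sqrt\lambda-\cH_\star+o(1)$. We obtain
\[
X\ge\E\int_S\bigl(P(\phi)+\Theta(v)-\cH_\star\bigr)+c\,\E\sum_j\cD_j(\lambda)-o(1)|S| .
\]
Setting $\delta_j=\cD_j(\lambda)+\int_{Q_j}\sd$ and using \eqref{e:hartree}, we conclude that
\begin{equation}\label{e:delta}
\E\sum_{j\in S}\delta_j\le CX+o(1)|S| .
\end{equation}

\emph{Step 3: the labels.}
On $S$ we have $(\lambda-r_i)^2\le C\sd_i$ and $\sd_i\le C(1+\sd)$. Since $r_0\ne r_1$, these imply
$\sd_i\le C(\sd+(\lambda-r_i)^2)$. For $j\in S$, let $\lambda_j$ be the average of $\lambda$ over $Q_j$, and choose
$i$ so that $r_i$ is closest to $\lambda_j$. At each point of $Q_j$ we have
$(\lambda_j-r_i)^2\le C(\sd+(\lambda-\lambda_j)^2)$. Hence $\int_{Q_j}\sd_i\le C\delta_j$.

If $\delta_j$ is below a small constant, the average of $m^2+v$ over $Q_j$ is therefore close to $\rho_i$. This
average is $\E[|\phi|_j^2\,|\,Y]$, and $Y$ determines $\sigma_j$, so $\sigma_j=i$. If $\delta_j$ is not small, we
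use $\sd_{\sigma_j}\le C(1+\sd)$. In both cases,
\begin{equation}\label{e:cell}
\int_{Q_j}\sd_{\sigma_j}\le C\delta_j .
\end{equation}
If $j\sim k$ lie in $S$ and $\sigma_j\ne\sigma_k$, then \eqref{e:cell} and the definition of $\cD_j$ give
$(r_1-r_0)^2\le C(\delta_j+\delta_k)$. So \eqref{e:P1} follows from \eqref{e:delta}.

Finally, the expectation of the integrand in \eqref{e:Q} is
\[
\E\bigl(P(\phi)-\cH_\star+2\sqrt{r_\alpha}-r_\alpha v-r_\alpha(m-b_\alpha\be)^2\bigr)+o(1).
\]
The function $2\sqrt{r_i}-r_iv$ is the tangent to $\Theta$ at $v_i$. So this expression is at least
$\E(P(\phi)+\Theta(v)-\cH_\star-C\sd_\alpha)-o(1)$. By \eqref{e:hartree} and \eqref{e:Q},
\[
c\|z\|^2\le X+C|\partial\alpha|+C\,\E\int_S\sd_\alpha+o(1)|S| .
\]
Since $\sd_\alpha\le C(\sd_\sigma+\mathbf 1_{\sigma\ne\alpha})$, the bounds \eqref{e:delta} and \eqref{e:cell}
give \eqref{e:P2}.
\end{proof}

\section{Energy and Entropy of Interfaces}\label{s:cut}

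Theorem~\ref{t:excess} concerns controls that are exactly Gaussian away from the interfaces. The true phases
are not, and their free energies differ from $f_i$ by an unknown $o(1)$ per unit volume. Inside a large droplet
this could outweigh the surface tension. We now remove this difficulty without computing the corrections.

Let $\alpha$ be a labelling that is a measurable function of $\phi$ and commutes with translations by $\Lambda$.
We regard it as a random variable under $\mu$, with expectation $\Av$ and Shannon entropy $\sS(\alpha)$. For an
integer $R\ge2$, consider the following conditions.
\begin{itemize}
\item[\textbf{L1}] One has $\alpha=\sigma$ on $(\partial\alpha)^{R-1}$.
\item[\textbf{L2}] One has $\mu(\alpha_0\ne\sigma_0)\le N^{-1/2}$.
\item[\textbf{L3}] Both $p_i=\mu(\alpha_0=i)$, $i=0,1$, are at least $1/4$.
\end{itemize}

\begin{theorem}[\textbf{Energy--entropy inequality}]\label{t:EE}
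There are constants $R$ and $C$ such that, for small $\eps$, every $\alpha$ satisfying
\textbf{\textup{L1}}--\textbf{\textup{L3}} obeys
\[
N\,\Av|\partial\alpha|\le C\,\sS(\alpha).
\]
\end{theorem}

For each value of $\alpha$, let $u=w^\alpha+z$ be the control given by \eqref{e:cond} for the measure $\mu$
conditioned on that value. We leave the dependence of $u$ and $z$ on $\alpha$ implicit. Then
\begin{equation}\label{e:avE}
\Av\,\cE(u)=F+\sS(\alpha)/N .
\end{equation}
Apply Theorem~\ref{t:excess} with $S=\Lambda$. Since $F\le f_i|\T|$ and $\sS(\alpha)\le|\T|$, we have
$\Av X\le|\T|/N$. By \textbf{L1}, $\partial\alpha\subset\partial_S\sigma$. So \textbf{L1} and \textbf{L2} alone imply
\begin{equation}\label{e:small}
\Av\bigl(\|z\|^2+|\partial\alpha|\bigr)\le o(1)|\T| .
\end{equation}

We need two lemmas, one for cutting controls and one for pasting them. Put
$\cG_i(z)=\cE(w^i+z)-\cE(w^i)$. By \eqref{e:EL}, $\cG_i(z)=\int_\T G_i[z]$, where
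\[
G_i[z]=\E\Bigl(\int_0^1\bigl((\cL z_t)^2+z_t^2\bigr)dt+V(\phi^i+Jz)-V(\phi^i)-V_i'(\phi^i)Jz\Bigr).
\]
This density vanishes on every cell on which $z$ does.

\begin{lemma}\label{l:cut}
For all controls $w,z$ and all $A\subset\Lambda$,
\begin{gather}
\cG_i(\psi_Az)\le\int\psi_A\,G_i[z]+C\|z\|^2_{\partial A},\label{e:cut1}\\
\cE(w+\psi_Az)+\cE(w+(1-\psi_A)z)\le\cE(w+z)+\cE(w)+C\|z\|^2_{\partial A}.\label{e:cut2}
\end{gather}
\end{lemma}

\begin{proof}
Since $V''\ge-C$, we have for $\psi\in[0,1]$
\[
V(\phi+\psi y)-V(\phi)\le\psi\bigl(V(\phi+y)-V(\phi)\bigr)+C\psi(1-\psi)y^2 .
\]
Moreover $\cK(\psi_Az)\le\E\iint\psi_A((\cL z)^2+z^2)+C\|z\|^2_{\partial A}$, because the two integrands agree
outside $\partial A$. This proves \eqref{e:cut1}. For \eqref{e:cut2}, add these bounds for $A$ and for its
complement, and note that the cross term in $\cK(w+z)$ is linear in $z$.
\end{proof}

The next lemma is the key point. It says that a piece of phase $i$, of any shape, cannot have less energy than the
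\emph{true} free energy of the same volume, up to a small boundary term. Write
$|z|_2^2=\E\int_0^1\int_\T z_t^2\,dx\,dt$.

\begin{lemma}\label{l:insert}
Let $A\subset\Lambda$ be a random set with translation invariant law, and let $p$ be the probability that
$0\in A$. For each value of $A$, let $z_A$ be a control that vanishes outside $A\setminus\partial A$. If
$\Av|z_A|_2^2\le\delta p|\T|$ for some $\delta\in(0,1]$, then
\[
\Av\,\cG_i(z_A)\ge p\,(F-f_i|\T|)-C\sqrt\delta\;\Av|\partial A| .
\]
\end{lemma}

\begin{proof}
Let $G_\delta$ be the infimum of $\cG_i(y)$ over all controls with $|y|_2^2\le\delta|\T|$. Then
$F-f_i|\T|\le G_\delta\le0$. Take such a control $y$ with $\cG_i(y)\le0$. Since $V''\ge-C$ and $\phi^i$ has bounded
moments,
\[
\cK(y)\le\cG_i(y)+C|y|_2^2+C|\T|^{1/2}|y|_2\le C\sqrt\delta\,|\T| .
\]
We paste $z_A$ into $y$. Draw $A$ at time $0$, independently of $(W,y)$, and put $y'=z_A+(1-\psi_A)y$. The two
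summands live on disjoint sets of cells, and $\Av\psi_A(x)=p$ for every $x$. Therefore
\[
|y'|_2^2\le\delta p|\T|+(1-p)|y|_2^2\le\delta|\T| ,
\]
so $y'$ is again admissible. By \eqref{e:cut1}, applied to the complement of $A$,
\[
G_\delta\le\cG_i(y')\le\Av\,\cG_i(z_A)+(1-p)\,\cG_i(y)+C\,\frac{\Av|\partial A|}{|\T|}\,\|y\|^2 .
\]
Letting $\cG_i(y)$ tend to $G_\delta$, we obtain $\Av\,\cG_i(z_A)\ge pG_\delta-C\sqrt\delta\,\Av|\partial A|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:EE}]
Write $\Gamma=\partial\alpha$ and $a_t=\Av(|\Gamma|+\|z\|^2_{\Gamma^t})$. For an integer $t\ge1$, we cut at distance
$t$ from $\Gamma$. Put
\[
\chi=\psi_{\Gamma^t},\qquad z_i=\psi_{\{\alpha=i\}}(1-\chi)z,\qquad
X_t=\cE(w^\alpha+\chi z)-\int f_\alpha .
\]
The function $\chi$ equals $1$ on $\Gamma^{t-1}$ and vanishes outside $\Gamma^{t+1}$. The control $z_i$ vanishes
outside $\{\alpha=i\}\setminus\Gamma$, and on that set $w^\alpha=w^i$. So \eqref{e:cut2} reads
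\[
\cE(w^\alpha+\chi z)+\cG_0(z_0)+\cG_1(z_1)\le\cE(u)+C\|z\|^2_{\Gamma^{t+1}\setminus\Gamma^{t-1}} .
\]
By \eqref{e:small} and \textbf{L3}, Lemma~\ref{l:insert} applies to $A=\{\alpha=i\}$ and $z_i$, with $\delta=o(1)$
independent of $t$. Since $p_0+p_1=1$, it gives
\[
\Av\bigl(\cG_0(z_0)+\cG_1(z_1)\bigr)\ge F-\Av\int f_\alpha-o(1)\,\Av|\Gamma| .
\]
When we combine these bounds with \eqref{e:avE}, the unknown quantity $F$ cancels:
\begin{equation}\label{e:Xt}
\Av X_t\le\sS(\alpha)/N+C(a_{t+1}-a_{t-1})+o(1)\,\Av|\Gamma| .
\end{equation}

Next apply Theorem~\ref{t:excess} to $w^\alpha+\chi z$ and $S=\Gamma^{t+1}$, noting that $|S|\le Ct^d|\Gamma|$. The field
of this control equals $\phi^u$ on $\Gamma^{t-1}$. By \textbf{L1}, its labels agree with $\alpha$ on $\Gamma$, so the left
side of \eqref{e:P1} is at least $|\Gamma|$. If $t\le R$, they agree with $\alpha$ on all of $\Gamma^{t-1}$. On
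$\Gamma^{t+1}\setminus\Gamma^{t-1}$ we bound the wrong labels by \eqref{e:label}. Thus \eqref{e:P1}, \eqref{e:P2} and
\eqref{e:Xt} give
\[
a_{t-1}\le C(a_{t+1}-a_{t-1})+C\,\sS(\alpha)/N+\bigl(o(1)+C\mathbf 1_{t>R}\bigr)t^d\,\Av|\Gamma| ,
\]
with constants independent of $R$ and $t$. Add $Ca_{t-1}$ to both sides and set $\theta=C/(C+1)<1$. Then
\[
a_{t-1}\le\theta a_{t+1}+\sS(\alpha)/N+\bigl(o(1)+\mathbf 1_{t>R}\bigr)t^d\,\Av|\Gamma| .
\]
The sequence $(a_t)$ is bounded, since the torus is finite. Iterating over $t=1,3,5,\dots$, we get
\[
\Av|\Gamma|\le a_0\le C\,\sS(\alpha)/N+\Bigl(o(1)+\sum_{t>R}\theta^{(t-1)/2}t^d\Bigr)\Av|\Gamma| .
\]
Fix $R$ so that the sum is at most $1/4$. The claim follows for small $\eps$.
\end{proof}

\section{The Phase Transition}\label{s:main}

Theorem~\ref{t:main} will follow from a statement that is uniform in the size of the domain.

\begin{theorem}[\textbf{Two phases}]\label{t:two}
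There is a choice of $\tau_\eps>0$, tending to $0$, with the following property. For small $\eps$ and every
$M\ge M_0(\eps)$, there are $\nu_M$ with $|\nu_M-\nu_\star|\le\tau_\eps/2$ and disjoint events $\Omega_0,\Omega_1$ such
that, at $\nu=\nu_M$,
\[
\Bigl|\mu(\Omega_i)-\frac12\Bigr|\le\frac CN,\qquad
\int\Bigl(\frac1{|\T|}\int_\T\phi^2\Bigr)\mu(d\phi\,|\,\Omega_i)=\rho_i+o(1).
\]
\end{theorem}

We first describe how to erase small contours. Regard labels as elements of $\Z/2\Z$, and let $D$ be the set of
nearest-neighbour edges of $\Lambda$ across which $\sigma$ changes. Call two edges of $D$ linked if they have endpoints
at distance at most $R$, with $R$ from Theorem~\ref{t:EE}. The connected components for this relation are the
\emph{contours}. The diameter of a contour $\cC$ is that of its set of endpoints, so that
$1\le\diam\cC\le(R+1)\,\#\cC$. Let $D_K$ be the union of the contours of diameter at least $K$.

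\begin{lemma}\label{l:erase}
For $1\le K\le M/4$, there is a labelling $\sigma^K$, depending equivariantly on $\sigma$, which changes exactly across
the edges of $D_K$, satisfies \textbf{\textup{L1}}, and obeys
\begin{equation}\label{e:erase}
|\{\sigma^K\ne\sigma\}|\le C\sum_{1\le k<K}k^{d-2}\,\#D_k .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cC$ be a contour of diameter less than $K$. It lies in a box of the same diameter, which we regard as a subset of
$\Z^d$. Each plaquette contains an even number of edges of $D$, all in one contour. Hence there is a function
$\tau_\cC$ with values in $\Z/2\Z$ that changes exactly across $\cC$. Since $d\ge2$, the complement of the box is
connected, and we may take $\tau_\cC=0$ there. Put
\[
\sigma^K=\sigma+\sum_{\diam\cC<K}\tau_\cC .
\]
The support of $\tau_\cC$ has volume at most $C(\diam\cC)^{d-1}\#\cC$, which gives \eqref{e:erase}.

Now let $\cC'$ be a contour of diameter at least $K$. The $R$-neighbourhood of its endpoints is connected and contains no
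endpoint of $\cC$, so $\tau_\cC$ is constant on it. It does not fit into the box of $\cC$, so the constant is $0$. Every
cell of $\partial\sigma^K$ is within distance $1$ of an endpoint of $D_K$, and \textbf{L1} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:two}]
\emph{Step 1: choice of $\nu_M$.}
In this step we let $\nu=\nu_\star+t$ with $|t|\le1$, and we use Theorem~\ref{t:excess} only at the parameter $\nu_\star$.
Take $\alpha=\sigma$, and let $u=w^\alpha+z$ be the controls of Section~\ref{s:cut} for the Gibbs measure at $\nu$. Put
$p=\mu(\sigma_0=1)$, $\rho=\rho_{\eps,M}(\nu)$ and $x^2=\Av(\|z\|^2+|\partial\alpha|)/|\T|$, with $x\ge0$. By
\eqref{e:label},
\begin{equation}\label{e:rho}
|\rho-(1-p)\rho_0-p\rho_1|\le C(x+x^2)+o(1).
\end{equation}
Indicate the parameter in the energy by a subscript. By \eqref{e:avE} and \eqref{e:fi}, we have for $i=0,1$
\[
\Av\,\cE_{\nu_\star}(u)=F_M(\nu)+\sS(\alpha)/N+t\rho|\T|\le\bigl(\cH_\star-2+t(\rho-\rho_i)+o(1)\bigr)|\T| .
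\]
Theorem~\ref{t:excess} with $S=\Lambda$ now gives $cx^2\le t(\rho-\rho_i)+o(1)$. For $t>0$, take $i=1$ and use
\eqref{e:rho}:
\[
cx^2+t(1-p)(\rho_1-\rho_0)\le Ct(x+x^2)+o(1).
\]
For small $t>0$, it follows that $1-p\le Ct+\eta_\eps/t$, where $0<\eta_\eps\to0$. In the same way,
$p\le C|t|+\eta_\eps/|t|$ for small $t<0$. Set $\tau_\eps=2\sqrt{\eta_\eps}$. Then $p=o(1)$ at $t=-\tau_\eps/2$ and
$p=1-o(1)$ at $t=\tau_\eps/2$. Since $p$ is continuous in $\nu$, there is $\nu_M$ in between at which $p=1/2$. From now on
$\nu=\nu_M$.

\emph{Step 2: the entropy of large contours.}
The labelling $\sigma^K$ is determined by $D_K$ and one further bit. Each contour in $D_K$ has at least $K/(R+1)$ edges,
and at most $C^l$ possible contours with $l$ edges contain a given edge. For a large constant $\beta$, the sum of
$e^{-\beta\#D'}$ over all possible values $D'$ of $D_K$ is therefore at most
\[
\exp\Bigl(dM^d\sum_{l\ge K/(R+1)}C^le^{-\beta l}\Bigr)\le\exp\bigl(M^de^{-K}\bigr).
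\]
By Jensen's inequality,
\begin{equation}\label{e:ent}
\sS(\sigma^K)\le\log2+\beta\,\Av\,\#D_K+M^de^{-K}.
\end{equation}

\emph{Step 3: induction on $K$.}
Suppose that $\sigma^K$ satisfies \textbf{L2}. Then it satisfies \textbf{L3}, because $p=1/2$. Since
$\#D_K\le C|\partial\sigma^K|$, Theorem~\ref{t:EE} and \eqref{e:ent} give, for large $N$,
\begin{equation}\label{e:DK}
\Av\,\#D_K\le\frac CN\bigl(1+M^de^{-K}\bigr).
\end{equation}
Conversely, suppose that \eqref{e:DK} holds for all indices below $K$, where $K\le M/4$. Then \eqref{e:erase} gives
\begin{equation}\label{e:L2}
\mu(\sigma^K_0\ne\sigma_0)\le\frac C{NM^d}\sum_{1\le k<K}k^{d-2}\bigl(1+M^de^{-k}\bigr)\le\frac CN ,
\end{equation}
so \textbf{L2} holds for $\sigma^K$ when $N$ is large. The constants do not depend on $K$ or $M$, and $\sigma^1=\sigma$.
By induction, \eqref{e:DK} and \eqref{e:L2} hold for all $K\le M/4$.

Take $K=\lfloor M/4\rfloor$, and let $\Omega_i$ be the event that $\sigma^K$ is identically $i$. By \eqref{e:DK}, the set
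$D_K$ is empty with probability at least $1-C/N$. Together with \eqref{e:L2} and $p=1/2$, this gives the bound on
$\mu(\Omega_i)$. By \eqref{e:small} for $\alpha=\sigma^K$, the control $w^i+z$ that belongs to $\Omega_i$ has
$\|z\|^2\le o(1)|\T|$. The last claim now follows from \eqref{e:label}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix a small $\eps$, and let $\tilde\rho_{i,M}$ be the conditional intensities in Theorem~\ref{t:two}. Evaluate the energy at
an arbitrary $\nu\in\R$ on the control \eqref{e:cond} for $\Omega_i$. This gives
\[
F_M(\nu)\le F_M(\nu_M)+N^{-1}\log4-(\nu-\nu_M)\,\tilde\rho_{i,M}|\T| .
\]
Let $M\to\infty$ along a subsequence on which $\nu_M\to\nu_c$ and $\tilde\rho_{i,M}\to\tilde\rho_i$. By Lemma~\ref{l:limit},
$F_M/|\T|$ converges locally uniformly to a concave function $F_\infty$, and so
\[
F_\infty(\nu)\le F_\infty(\nu_c)-(\nu-\nu_c)\tilde\rho_i\qquad\text{for all $\nu$ and for }i=0,1 .
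\]
Since $\rho_\eps=-F_\infty'$, it follows that
\[
\rho_\eps(\nu_c-)\le\tilde\rho_0=\rho_0+o(1),\qquad\rho_\eps(\nu_c+)\ge\tilde\rho_1=\rho_1+o(1).
\]
Thus $\rho_\eps$ jumps at $\nu_c$, and $|\nu_c-\nu_\star|\le\tau_\eps/2$. Finally, for $|\nu-\nu_\star|\le\tau_\eps$, the bound
\eqref{e:small} gives $x=o(1)$ in \eqref{e:rho}. Hence
\begin{equation}\label{e:mix}
\rho_{\eps,M}(\nu)=\rho_0+\mu(\sigma_0=1)\,(\rho_1-\rho_0)+o(1),
\end{equation}
which provides the opposite bounds on $\rho_\eps(\nu_c\pm)$.
\end{proof}

\section{Approximation of the Stationary States}\label{s:stat}

\begin{proof}[Proof of Theorem~\ref{t:coex}]
We construct $U_1$; for $U_0$ one approaches $\nu_c$ from the left. Fix a small $\eps$. Choose $\nu_n\downarrow\nu_c$ and
$M_n\to\infty$ such that $\rho_{\eps,M_n}(\nu_n)\to\rho_\eps(\nu_c+)$. By \eqref{e:mix}, $\mu(\sigma_0=0)=o(1)$ for large $n$.
Take the controls of Section~\ref{s:cut} for $\alpha=\sigma$, and draw $\alpha$ at time $0$. The resulting field $\phi$ has law
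$\mu$, and by \eqref{e:small}
\[
\E\int_\T(\phi-\phi^1)^2\le C\,\Av\bigl(\|z\|^2+|\partial\alpha|+|\{\alpha=0\}|\bigr)\le o(1)|\T| .
\]
Translate the pair $(\phi,\phi^1)$ by a uniformly distributed period of $\be$, and return to the original variables. This gives
an invariant coupling with the required bound on each torus. The Gaussian part converges in law to $\Psi_1$ as $n\to\infty$.

It remains to pass to the limit in the equation. Here constants may depend on $\eps$. Let $U^{(n)}$ be the stationary solution
on the $n$-th torus, with the above field as its value at time $0$. The representation $\phi=W_1+Ju$, the bound
$\cE(u)\le C|\T|$ and translation invariance show that, for every cube $B$,
\[
\sup_n\E\bigl(\|U^{(n)}(t)\|^2_{H^{1/4}(B)}+\|U^{(n)}(t)\|^4_{L^4(B)}\bigr)<\infty .
\]
On bounded time intervals, the drift in \eqref{SH} is then bounded in probability in $L^{4/3}_tH^{-4}(B)$. Hence $U^{(n)}$ is
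bounded in probability in $C^{1/4}_tH^{-4}(B)$. By the compact embeddings in \cite[Section~2]{FG}, the laws of $U^{(n)}$ are
tight in $L^2_{\rm loc}(\R^d\times\R)\cap C(\R;H^{-5}_{\rm loc})$.

Pass to a subsequence on which the solutions, the noises and the Gaussian fields converge jointly in law. The $L^4$ bound
upgrades the convergence to $L^3_{\rm loc}$, so the limit $U_1$ solves \eqref{SH}. Stationarity, translation invariance and
independence of the future noise pass to the limit. So does the coupling bound, by Fatou's lemma. Since $b_0\ne b_1$, the means
of $U_0$ and $U_1$ differ for small $\eps$.
\end{proof}

\section{Approximation of the Quartic Term}\label{s:quartic}

This section proves Proposition~\ref{p:hartree}. We observe $\phi$ through a very noisy Gaussian channel. This way of
decomposing a measure at small entropy cost is due to Eldan \cite{El}; we use the formulation of El Alaoui and Montanari
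\cite{EM}. The observation reveals the coherent part of $\phi$. We then show, by a Stein identity, that the rest is pointwise a
mixture of centred Gaussians. The use of an unbiased estimator built from a heavily smoothed observation was suggested by
PAC-Bayesian bounds for random tensors \cite{AA}.

We may assume that $S$ is not empty. Set
\[
n=\lceil\log\log(1/\eps)\rceil,\qquad\beta=n^2,\qquad\Sigma=\{k:|s(k)|\le n\}.
\]
Let $\Pi$ be the projection onto the Fourier modes in $\Sigma$. Let $Z$ be the centred Gaussian field with covariance
$(|\T|/\#\Sigma)\,\Pi$, which is stationary with unit variance. By \eqref{e:dos}, $\#\Sigma\le CnN|\T|$. Fix a smooth even
probability density supported in the unit ball, and let $\varphi$ be its rescaling to the ball of radius $\eps^{1/2}$. We write
$[G]=\varphi*G$ for the local average of $G$, and $\|\cdot\|_2$ for the norm of $L^2(\T)$.

\begin{lemma}\label{l:shell}
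Let $G$ be a random field independent of $Z$, and let $\kappa=Cn^{1/2}\eps^{1/4}\,\E\|G\|_2^2$. Let $\Phi$ be a function with
$\E\,\Phi(Z(0))=0$ and $\E|\Phi(Z(0))|^2\le1$. Then
\[
\E\bigl\|\Pi\bigl(Z(G-[G])\bigr)\bigr\|_2^2\le\kappa,\qquad\E\bigl\|[\Phi(Z)G]\bigr\|_2^2\le\kappa .
\]
If in addition $\E\,Z(0)\Phi(Z(0))=0$, then $\E\|\Pi(\Phi(Z)G)\|_2^2\le\kappa$.
\end{lemma}

\begin{proof}
Let $\varsigma$ be the uniform probability measure on $\Sigma$. If $k$ and $k+q$ lie in $\Sigma$, then $\eps k\cdot q/|q|$ is
confined to an interval of length $2n/|q|$. A slab of this width occupies a fraction at most $C(n/|q|)^{1/2}$ of any circle or
sphere of radius close to $1$. Also, $|\cdot-q|^{-1/2}$ is integrable over such a sphere, uniformly in $q$. Hence, for all $q$,
\begin{equation}\label{e:geom}
\varsigma(\Sigma-q)\le Cn^{1/2}(1+|q|)^{-1/2},\qquad\int(1+|k+q|)^{-1/2}\varsigma(dk)\le C\eps^{1/2}.
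\end{equation}
If $T$ is a Fourier multiplier, and $\Xi$ is a stationary field independent of $G$ with spectral measure $\varsigma_\Xi$, then
\[
\E\|T(\Xi G)\|_2^2=\sum_q\E|\hat G(q)|^2\int|T(k+q)|^2\varsigma_\Xi(dk).
\]
The first claim follows from \eqref{e:geom} and $|1-\hat\varphi(q)|^2\le C\eps^{1/4}|q|^{1/2}$, where $\hat\varphi$ is the symbol
of $G\mapsto[G]$. By the Hermite expansion, $\Phi(Z)$ has spectral measure $\sum_{l\ge1}a_l\varsigma^{*l}$, with $a_l\ge0$ and
$\sum a_l\le1$. The second claim then follows from \eqref{e:geom} and $|\hat\varphi(k)|^2\le C\eps^{-1/4}(1+|k|)^{-1/2}$. In the
last claim $a_1=0$, and the two bounds in \eqref{e:geom} give $\varsigma^{*l}(\Sigma-q)\le C(n\eps)^{1/2}$ for $l\ge2$.
\end{proof}

We now construct $Y$. Let $\chi=\psi_{S^2}$, which equals $1$ on $S^1$ and vanishes outside $S^3$. Let $W'$ be the part of $W_1$
with $|s(k)|\le\sqrt n$. By \eqref{e:dos}, $W_1-W'$ has variance $o(1)$. By the hypothesis on $u$,
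$\E\|\cL(\chi(W'+Ju))\|_2^2\le Cn|S|$. Since $|s|>n$ outside $\Sigma$, we get
\begin{equation}\label{e:conc}
\E\|(1-\Pi)(\chi\phi)\|_2^2\le o(1)|S| .
\end{equation}
Let $Z_1,\dots,Z_n$ be copies of $Z$, independent of each other and of $\phi$. For $0\le l\le n$, put
\[
Y_l=\bigl((\sigma_j(\phi))_{j\in S},\ \Pi(\chi\phi)+\beta Z_1,\ \dots,\ \Pi(\chi\phi)+\beta Z_l\bigr),
\qquad m_l=\E[\phi|Y_l].
\]
The observations are conditionally independent given $\phi$, and each is a Gaussian shift. Therefore
\[
\sI(\phi;Y_l)\le|S|+n\,\frac{\#\Sigma}{2\beta^2|\T|}\,\E\|\chi\phi\|_2^2\le o(1)N|S| .
\]
By orthogonality of martingale increments, there is $l<n$ with
\begin{equation}\label{e:incr}
\E\|\chi(m_{l+1}-m_l)\|_2^2\le C|S|/n .
\end{equation}
We take $Y=Y_l$, so that $m=m_l$. We put $\eta=\phi-m$ and $\omega=[\eta^2]$.

\begin{lemma}\label{l:stein}
Fix $t\in\R$ and a Lipschitz function $f:\R\to[-1,1]$. Then, for all $Y$-measurable fields $\zeta$ with $|\zeta|\le1$,
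\[
\Bigl|\E\int_S(\eta-\ii t\omega)\,e^{\ii t\eta}f(\omega)\,\zeta\Bigr|\le o(1)|S| .
\]
\end{lemma}

\begin{proof}
Constants may depend on $t$ and $f$. Write $A\approx B$ if $\E\|A-B\|_2^2\le C\eps^c|S|$. This relation survives multiplication
by $\beta$ or $e^{t^2\beta^2}$, since these grow more slowly than any power of $1/\eps$.

Let $\tilde\eta=\Pi(\chi\eta)$ and $\tilde\omega=[\tilde\eta^2]$. By \eqref{e:conc},
$\E\|\chi\eta-\tilde\eta\|_2^2\le o(1)|S|$. Write $Z=Z_{l+1}$, which is independent of $(\phi,Y)$. The field
$\eta^*=\tilde\eta+\beta Z$ is $Y_{l+1}$-measurable. We compare the two fields
\[
G=\mathbf 1_S\,\zeta f(\tilde\omega)\,e^{\ii t\tilde\eta},\qquad
G^*=\mathbf 1_S\,\zeta f\bigl([(\eta^*)^2]-\beta^2\bigr)\,e^{\ii t\eta^*+t^2\beta^2/2},
\]
of which the second is $Y_{l+1}$-measurable. We have
$[(\eta^*)^2]-\beta^2-\tilde\omega=2\beta[Z\tilde\eta]+\beta^2[(Z^2-1)\chi]$ on $S$. So Lemma~\ref{l:shell} gives
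\[
G^*\approx G\,e^{\ii t\beta Z+t^2\beta^2/2}=G\bigl(1+\ii t\beta Z+\Phi(Z)\bigr),
\]
where $\Phi$ contains only Hermite polynomials of degree at least two. Using Lemma~\ref{l:shell} again,
\begin{equation}\label{e:Gstar}
\Pi G^*\approx\Pi G+\ii t\beta\,\Pi(Z[G]),\qquad[G^*]\approx[G].
\end{equation}

Let $B$ be the pointwise projection of $[G^*]$ onto the closed unit disc. Then $B-[G]$ is bounded by $2$, is supported in $S^1$,
and is $\approx0$. The fields $Z$ and $\chi\eta$ have fourth moments of order $|S|$ on $S^1$. So the Cauchy--Schwarz inequality
gives $\beta Z(B-[G])\approx0$ and $\chi\eta(B-[G])\approx0$. Hence $\E\|\eta^*(B-[G])\|_2^2\le o(1)|S|$.

Now consider the $Y_{l+1}$-measurable field $T=\Pi(G^*-\ii t\eta^*B)$. By \eqref{e:Gstar}, the two terms containing $\beta Z$
cancel, and
\[
\E\bigl\|T-\Pi\bigl(G-\ii t\tilde\eta[G]\bigr)\bigr\|_2^2\le o(1)|S| .
\]
In particular $\E\|T\|_2^2\le C|S|$. By \eqref{e:incr},
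\[
\E\int\tilde\eta\,T=\E\int\chi\eta\,T=\E\int\chi(m_{l+1}-m_l)\,T=O\bigl(n^{-1/2}|S|\bigr).
\]
Since $\int\tilde\eta^2[G]=\int\tilde\omega G$, we conclude that $\E\int(\tilde\eta-\ii t\tilde\omega)G=o(1)|S|$.

This is the claim with $(\tilde\eta,\tilde\omega)$ in place of $(\eta,\omega)$. The quantity
$\delta=|\eta-\tilde\eta|+|\omega-\tilde\omega|$ satisfies $\E\int_S\delta\le o(1)|S|$, and the two integrands differ by at most
$C\delta+C(|\eta|+\omega)\min\{1,\delta\}$. As $\E\int_S(\eta^2+\omega^2)\le C|S|$, the Cauchy--Schwarz inequality finishes the
proof.
\end{proof}

For the coherent part, we use the fact that rolls have the smallest fourth moment among waves of given intensity. The
integration by parts below is a real-space form of an identity used by Foschi \cite{Fo}.

\begin{lemma}\label{l:roll}
Let $\fm$ be a stationary random field on $\R^d$ with $(1+\Delta)\fm=0$ and $\E\,\fm(0)^4<\infty$. Then
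$\E\,\fm(0)^4\ge\frac32(\E\,\fm(0)^2)^2$.
\end{lemma}

\begin{proof}
The spectrum of $\fm$ lies on the unit sphere. So $\fm$ equals its convolution with a suitable Schwartz function, and its
derivatives have finite fourth moments. From $\E\,\mathrm{div}(\fm^3\nabla\fm)=0$ we get
$\E\,\fm^4=3\,\E\,\fm^2|\nabla\fm|^2=\frac34\E|\nabla(\fm^2)|^2$. The spectrum of $\fm^2$ lies in the ball of radius $2$, so
$\E|\nabla(\fm^2)|^2\le4(\E\,\fm^4-(\E\,\fm^2)^2)$. Combining the two gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:hartree}]
Only \eqref{e:hartree} remains to be shown. Take any sequence $\eps\to0$, together with admissible $M$, $\nu$, $S$ and $u$. Let $x$
be uniformly distributed in $S$, independently of everything else. It suffices to show that, along a subsequence,
\begin{equation}\label{e:goal}
\liminf\E\bigl(P(\phi)+\Theta(v)-\cH_\star-c\,\sd\bigr)(x)\ge0,
\end{equation}
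for a constant $c>0$ that does not depend on the sequence.

Put $\tilde m=\Pi(\chi m)$, $\fm=\tilde m(x+\eps\,\cdot)$ and $\vartheta=x_1/\eps\bmod2\pi$. By \eqref{e:conc},
$m(x)-\fm(0)\to0$ in $L^2$. Since $\tilde m$ has spectrum in $\Sigma$, every derivative of $\fm$ has bounded second moments, and
$(1+\Delta)\fm\to0$. Furthermore, $\eta(x)$ and $m(x)$ are bounded in $L^4$, while $\omega(x)$, $v(x)$ and $[v](x)$ are bounded in
$L^2$. Along a subsequence, we therefore have convergence in law
\[
\bigl(\eta(x),\omega(x),v(x),[v](x),\vartheta,\fm\bigr)\to(\eta,\omega,v,\bar v,\vartheta,\fm),
\]
with the last component in $C^\infty(\R^d)$. From now on the letters denote the limits. We write $m=\fm(0)$ and
$\be=\sqrt2\cos\vartheta$, and $P$ is taken at $\nu=\nu_\star$. The integrand in \eqref{e:goal} is continuous and bounded below by
$-C(1+m^2+v)$, which is uniformly integrable. By Fatou's lemma, it is enough to show that its expectation in the limit is
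non-negative.

By Lemma~\ref{l:stein}, the characteristic function $\Upsilon$ of $\eta$, conditional on $(\omega,v,\bar v,\vartheta,\fm)$,
solves $\Upsilon'(t)=-t\omega\Upsilon(t)$. So $\eta$ is conditionally Gaussian, with mean $0$ and variance $\omega$. For bounded
continuous functions $\zeta$ of $(v,\bar v,\vartheta,\fm)$, the identities $\E\,\eta^2\zeta=\E\,v\zeta$ and
$\E\,\omega\zeta=\E\,\bar v\zeta$ hold before the limit, and they pass to the limit by uniform integrability. Hence
$v=\bar v=\E[\omega\,|\,v,\vartheta,\fm]$. By Jensen's inequality $\E\,\omega^2\ge\E\,v^2$, and so
\begin{equation}\label{e:wick}
\E\,P(m+\eta)\ge\E\bigl(-\nu_\star(m^2+v)+\tfrac12m^4+3m^2v+\tfrac32v^2-2h\be m\bigr).
\end{equation}

For fixed $y\in\R^d$, replacing $x$ by $x+\eps y$ changes its law by $O(\eps)$ in total variation, and changes $[v](x)$ by
$O(\eps^{1/2})$ in $L^1$. The limit law is therefore invariant under
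\[
(\fm,\vartheta,v)\mapsto(\fm(\cdot+y),\vartheta+y_1,v).
\]
Let $\cI$ be the invariant $\sigma$-field of this action, and put $a=\E[m^2|\cI]^{1/2}$ and $b=\E[\be m|\cI]$. Then $v$ is
$\cI$-measurable, $\E[\be^2|\cI]=1$, and $b\le a$. Lemma~\ref{l:roll}, applied conditionally, gives $\E[m^4|\cI]\ge\frac32a^4$.
Let $\tilde\cH$ be $\cH_{\nu_\star}$ with $1/v$ replaced by $\Theta(v)$. By \eqref{e:wick},
\begin{equation}\label{e:pin}
\E\bigl(P(m+\eta)+\Theta(v)-\cH_\star\bigr)\ge\E\bigl(\tilde\cH(a,v)-\cH_\star+2h(a-b)\bigr).
\end{equation}
On the other hand,
\[
\E[\sd_i|\cI]\le(a-b_i)^2+2b_i(a-b)+(v-v_i)^2 .
\]
By \eqref{e:growth}, and because $h>0$, the right side of \eqref{e:pin} is at least $c\,\E\min_i\E[\sd_i|\cI]\ge c\,\E\,\sd$.
This proves \eqref{e:goal}.
\end{proof}

\appendix
\section{Technical Estimates}

\subsection{The Hartree function}

Define
\[
h_c=\max_{0<y<3}\Phi(y),\qquad\Phi(y)=\frac{3y(3-y)}{2(3+y)(y+\frac32)^{3/2}} .
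\]
Note that $h_c\ge\Phi(3/4)=1/5$.

\begin{lemma}\label{l:H}
Let $0<h<h_c$. There is a unique $\nu_\star$ for which $\cH_\nu$ has more than one global minimiser. There are then exactly two,
and they satisfy $0<b_0<b_1$, $r_0<r_1$ and $\rho_0<\rho_1$. For large $L$, the function
$\tilde\cH=\cH_{\nu_\star}-1/v+\Theta(v)$ satisfies
\begin{equation}\label{e:growth}
\tilde\cH(b,v)-\cH_\star\ge c\min_i\bigl((b-b_i)^2+(v-v_i)^2\bigr),\qquad b,v\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\cH_\nu$ is strictly convex in $v$. Its minimum $k_\nu(b)$ over $v$ is attained at $v=r^{-1/2}$, where
\begin{equation}\label{e:r}
r-3r^{-1/2}=3b^2-\nu .
\end{equation}
So $r$ and $b^2+v=(\nu+r)/3$ increase strictly with $b$. We have $k_\nu'(0)=-2h$, and $k_\nu'(b)=2b(r-\hat r)$ for $b>0$, where
$\hat r=h/b+\frac32b^2$. The left side of \eqref{e:r} has positive derivative in $r$. Hence $k_\nu'(b)$ is a smooth positive multiple
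of $\hat\nu(b)-\nu$, where
\[
\hat\nu(b)=3b^2+3\hat r^{-1/2}-\hat r .
\]
This function runs from $-\infty$ to $+\infty$. With $y=h/b^3$, one computes
\[
\hat\nu'(b)=b\,(3+y)\bigl(1-\Phi(y)/h\bigr).
\]
For $y\ge3$ we have $\Phi\le0$. On $(0,3)$, the function $\log\Phi$ is strictly concave in $\log y$ and tends to $-\infty$ at both
ends. So $\hat\nu'$ has exactly two zeros, and its signs are $+,-,+$.

Let $\nu_-<\nu_+$ be the two critical values of $\hat\nu$. For $\nu\notin(\nu_-,\nu_+)$, the function $k_\nu$ has a single local
minimum. For $\nu\in(\nu_-,\nu_+)$ it has exactly two, and both are non-degenerate. The left one is lower near $\nu_-$, and the
right one is lower near $\nu_+$. The difference of their values is strictly monotone in $\nu$, because
$\partial_\nu\cH_\nu=-(b^2+v)$. This determines $\nu_\star$, and the Hessian of $\cH_{\nu_\star}$ is positive definite at both
minimisers.

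Finally, $\cH_{\nu_\star}-1/v\ge\frac12(b^2+v)^2-C$. We have $\Theta(v)=1/v$ on $[1/L,L]$, while $\Theta\ge L$ below this interval
and $\Theta\ge-v$ above it. For large $L$, it follows that $\tilde\cH\ge\cH_\star+1$ whenever $v\notin[1/L,L]$. So $\tilde\cH$ is
continuous, has the same two non-degenerate minimisers, and grows at least quadratically. This gives \eqref{e:growth}.
\end{proof}

\subsection{The infinite volume limit}

\begin{lemma}\label{l:limit}
For fixed $\eps$, the functions $F_M/|\T|$ converge locally uniformly, as $M\to\infty$, to a concave function $F_\infty$.
Consequently $\rho_{\eps,M}\to\rho_\eps=-F_\infty'$ wherever this derivative exists.
\end{lemma}

\begin{proof}
By concavity, pointwise convergence is enough. Constants may depend on $\eps$ and $\nu$, and we write $\T_M$ for $\T$. Clearly
$|F_M|\le CM^d$. Take a control on $\T_M$ with $\cE(u)=F_M$, and translate $(W,u)$ by a uniform element of $\Lambda$. Since
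$V\ge\frac14\phi^4-C$, every cell then satisfies $\|u\|^2_{Q_j}+\E\int_{Q_j}(\phi^u)^4\le C$.

Let $\mathsf k$ be the kernel of $(2N\cA)^{-1/2}$ on $\R^d$. All derivatives of its symbol are in $L^2$, so
$(1+|x|)^l\mathsf k\in L^2$ for every $l$. On any torus, $W$ is the convolution of $\mathsf k$ with a periodically extended
cylindrical Wiener process.

For $M'>M$, place $\lfloor M'/M\rfloor^d$ disjoint boxes $B$, of $M^d$ cells each, in $\T_{M'}$. Let $W^B$ be the Brownian motion on
$\T_M$ built from the noise in $B$. Let $u^B$ be independent copies of the above control, driven by $W^B$, with fields $\phi^B$. Put
$u=\sum_B\chi_Bu^B$, where $\chi_B=\psi_{B\setminus\partial B}$. On $B$,
\[
\phi^u-\phi^B=(W_1-\chi_BW_1^B)-(1-\chi_B)\phi^B .
\]
The decay of $\mathsf k$ gives $\E\int_B|\phi^u-\phi^B|^4\le CM^{d-1}$. By H\"older's inequality, each box contributes at most
$F_M+CM^{d-1/4}$ to $\cE(u)$. Each remaining cell contributes at most $C$. Hence
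\[
\limsup_{M'\to\infty}\frac{F_{M'}}{|\T_{M'}|}\le\frac{F_M}{|\T_M|}+CM^{-1/4},
\]
and taking the lower limit in $M$ proves the convergence.
\end{proof}

\end{document}
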